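\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\cc}{\mathbb{C}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fY}{\mathfrak{Y}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\lih}{\mathfrak{h}}
\newcommand{\liz}{\mathfrak{z}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\nil}{\mathrm{nil}}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ic}{ic}
\DeclareMathOperator{\rk}{rk}

\begin{document}

\title{Intersection cohomology of $U(p,q)$ representation spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
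\maketitle

\section{Introduction}

Fix a compact Riemann surface $\Sigma$ of genus $g\ge2$ and put
$\pi=\pi_1(\Sigma)$. For a real reductive group $G$, the conjugacy
classes of reductive representations form a space
$$X(G)=\Hom^{red}(\pi,G)/G.$$
It is almost always singular, and one would like to know its
intersection cohomology. In this paper we compute the intersection Betti
numbers of every component of $X(U(p,q))$ and $X(PU(p,q))$, for all $p$,
$q$ and $g$.

For compact groups the question goes back to F.~Kirwan \cite{Kir}.
Y.-H.~Kiem \cite{Kiem} showed that $IH^*(X(G))$ is then a truncation of
the equivariant cohomology of $\Hom(\pi,G)$, because each stabilizer acts
on its slice with weights symmetric about the origin. The same symmetry
underlies the later formulas for the Betti numbers, found in
\cite{MR,Mei} for $U(n)$ and in \cite{BDIKP} for all compact groups.
It is also present for $GL_n(\cc)$, where the answer follows from
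\cite{DHS,Sch,Mel}.

Less is known for $U(p,q)$. The components are moduli spaces of Higgs
bundles \cite{BGG}. Smooth ones were treated by N.~Hitchin \cite{Hi} in
rank two and by P.~Gothen \cite{Go} in rank three, and R.~Wentworth and
G.~Wilkin \cite{WW} found the equivariant cohomology for $U(2,1)$.
S.~Mozgovoy and O.~Schiffmann \cite{MS} counted the points of the moduli
stacks in every rank. This gives the Betti numbers when rank and degree
are coprime, as does the recursion of \cite{GH}. For $U(p,p)$ with
maximal Toledo invariant, M.~Ballandras and O.~Garc\'{\i}a-Prada \cite{BG}
obtained the intersection cohomology from the Cayley correspondence.
The remaining singular components present two difficulties. The Toledo
invariant destroys the symmetry of the weights, so that neither Kiem's
theorem nor the usual Donaldson--Thomas theory applies (see the
introduction of \cite{MS}). Moreover the moduli stack is itself singular.

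Our answer is Theorem \ref{main}. We factor the generating series of
Mozgovoy and Schiffmann into plethystic exponentials. From the resulting
invariants of type $U(p,p)$ and Toledo invariant zero we subtract a shift
of the Poincar\'e polynomial of the $GL_p(\cc)$ Higgs moduli space. Then
we apply certain universal polynomials $\Phi_\gamma$. The last step deals
with the first difficulty and the subtraction deals with the second. The
$\Phi_\gamma$ are constructed in \S2 by a finite recursion which truncates
Laurent series. This kind of recursion is due to D.~Kazhdan and
G.~Lusztig \cite{KL}, and a closely related rule appears in the Coulomb
branch formula of Manschot, Pioline and Sen \cite{MPS}.

In \S3 we describe the moduli stack by a function on a larger smooth
stack, and use vanishing cycles to see how the invariants behave under
Verdier duality. The idea of letting the Higgs field acquire poles for
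such a purpose comes from \cite{MSh,KM}. In \S4 we use the quadratic local
model of Goldman--Millson and Simpson to prove a lower bound for weights
at each singular point. This is the key estimate, and it requires no
symmetry of the Euler form. Duality and the estimate together characterize
the intersection complex, and in \S5 we deduce the formula. We also show
there that the monodromy of the intersection cohomology, as the curve
varies, factors through $Sp_{2g}(\zz)$.

Examples are worked out in \S6. In genus two, the component of
$X(PU(2,1))$ containing the trivial representation turns out to have
intersection Betti numbers
$$1,\ 4,\ 8,\ 16,\ 33,\ 52,\ 62,\ 60,\ 51,\ 24,\ 10,\ 4,\ 1.$$

We use rational coefficients and the middle perversity throughout, and
write $IP_t=\sum_k t^k\dim IH^k$.

\section{Higgs bundles and generating series}

A \emph{$U(p,q)$-Higgs bundle} is a pair $F=(E,\theta)$, where
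$E=E_0\oplus E_1$ is a $\zz/2$-graded vector bundle with $\rk E_0=p$,
$\rk E_1=q$, and $\theta:E\to E\otimes K$ is odd. Here $K$ is the
canonical bundle. The class of $F$ is $\gamma=(p,q,a,b)$, where
$a=\deg E_0$ and $b=\deg E_1$. We put
$$n=p+q,\qquad \mu=\frac{a+b}{n},\qquad \tau=a-\mu p,\qquad
d=(g-1)n^2+1.$$
The Toledo invariant is $2\tau$. Stability is tested by the slope $\mu$ on
graded $\theta$-invariant subbundles. Let $\fM_\gamma$ be the stack of
semistable objects of class $\gamma$ and $M_\gamma$ its moduli space.
We need the following facts. The second is the nonabelian Hodge
correspondence.

\begin{theorem}\label{bgg}\cite{BGG}
(1) $M_\gamma$ is empty unless $|\tau|\le(g-1)\min(p,q)$.

(2) $X(U(p,q))$ is homeomorphic to the disjoint union of the $M_\gamma$
with $a+b=0$, and $X(PU(p,q))$ to the disjoint union of the
$M_\gamma/\mathrm{Pic}^0(\Sigma)$ for $(a,b)\in\zz^2/\zz(p,q)$.

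(3) Suppose $p\ne q$, $m=\min(p,q)>0$ and $|\tau|=(g-1)m$. Then
$M_\gamma\cong M_{\gamma'}\times M_{\gamma-\gamma'}$, where $\gamma'$ has
ranks $(m,m)$ and the same $\mu$ and $\tau$ as $\gamma$.
\end{theorem}

\begin{definition}
A class is \emph{rigid} if it is as in (3). It is \emph{neutral} if $p=q$
and $a=b$.
\end{definition}

Fix $\mu$, and let $\Gamma$ be the set of nonzero classes of slope $\mu$
satisfying the inequality in (1). This is a semigroup with finitely many
elements of each rank. The groups $\Ext^i(F,F')$ are the hypercohomology
of $\mathcal{H}om^{ev}(E,E')\to\mathcal{H}om^{odd}(E,E')\otimes K$. By
Serre duality, $\Ext^2(F,F)$ is dual to the space of odd endomorphisms of
$E$ commuting with $\theta$. By Riemann--Roch, the Euler form is
\begin{equation}\label{euler}
\begin{split}
\chi(\gamma,\gamma')&=-(g-1)nn'+\omega(\gamma,\gamma'),\\
\omega(\gamma,\gamma')&=(p-q)(a'-b')-(p'-q')(a-b).
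\end{split}
\end{equation}
The neutral classes of $\Gamma$ form one ray, which lies in the kernel of
the skew form $\omega$.

Let $u$ be a variable and put
$$\LL=u^2,\qquad \kappa=\frac{u}{1-u^2}.$$
We denote by $\cO\subset\qq(u)$ the ring of functions regular at $u=0$.
We shall work in commutative $\qq(u)$-algebras of series graded by
$\Gamma\cup\{0\}$. They carry Adams operations $\Psi^k$, which multiply
degrees by $k$ and send $u$ to $u^k$. As usual
$\Exp(x)=\exp\sum_k\Psi^k(x)/k$. For $x,y$ of degrees $\gamma,\gamma'$
we define a second product by
$$x*y=\LL^{\omega(\gamma,\gamma')}xy.$$
Choose a linear form $\zeta:\zz^4\to\mathbb{R}$ whose coefficients are
independent over $\qq$. Then $\zeta/n$ orders the rays of $\Gamma$
totally. By induction on rank, a series $A=1+\sum_\gamma A_\gamma$ has a
unique factorization
\begin{equation}\label{fact}
A=\mathop{{\prod}^*}_{\text{rays }R}
\Exp\Bigl(\kappa\sum_{\gamma\in R}\Omega_\gamma\Bigr),
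\end{equation}
the $*$-product being taken in decreasing order. We call the
$\Omega_\gamma$ the \emph{invariants} of $A$.

To construct the polynomials $\Phi_\gamma$, regard all the
$\Psi^k\Omega_\gamma$ as independent variables and define $A$ by
(\ref{fact}). Suppose that for each $\gamma'$ of rank less than $n$ we
have defined $\Phi_{\gamma'}$, equal to $\Omega_{\gamma'}$ plus a
polynomial in the variables attached to classes of still smaller rank.
This change of variables is triangular. So for $\gamma$ of rank $n$ we can
write uniquely
$$A_\gamma=\kappa\Bigl(\Omega_\gamma+\sum_{\mathfrak m}
c_{\mathfrak m}(u)\,\mathfrak m\Bigr),\qquad c_{\mathfrak m}\in\qq(u),$$
where $\mathfrak m$ runs over the monomials of degree $\gamma$ in the
$\Psi^k\Phi_{\gamma'}$ with $n'<n$. If $c=\sum_kc_ku^k$ is the expansion of
a rational function at $0$, put
$$\langle c\rangle=c_0+\sum_{k>0}c_{-k}(u^k+u^{-k}).$$
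We now define
\begin{equation}\label{phi}
\Phi_\gamma=\Omega_\gamma+\sum_{\mathfrak m}
\langle c_{\mathfrak m}\rangle\,\mathfrak m .
\end{equation}
Since $c-\langle c\rangle\in u\cO$, we get the two properties that will be
used.

\begin{proposition}\label{univ}
(1) $\Phi_\gamma$ is a polynomial in the $\Psi^k\Omega_{\gamma'}$. Its
coefficients are Laurent polynomials invariant under $u\mapsto u^{-1}$.

(2) $A_\gamma-\kappa\Phi_\gamma$ is a polynomial in the
$\Psi^k\Phi_{\gamma'}$ with $n'<n$, with coefficients in $u^2\cO$.
\end{proposition}

If $\omega$ vanishes on all the classes that occur in decompositions of
$\gamma$, then every $c_{\mathfrak m}$ lies in $u\cO$ and
$\Phi_\gamma=\Omega_\gamma$. This is what happens for $U(n)$.

\section{A smooth extension of the moduli stack}

In this section we lift the generating series of the stacks $\fM_\gamma$
to the level of sheaves, and determine the Verdier duals of its invariants.

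For a variety $Z$, let $\cK(Z)$ be the rational Grothendieck group of mixed
Hodge modules on $Z$, with a square root $u$ of $\LL=[\qq(-1)]$ adjoined.
It is a free $\qq[u^{\pm1}]$-module. Its \emph{standard basis} consists of
the classes $u^{-w}[\mathcal S]$, with $\mathcal S$ simple of weight $w$.
Simple Hodge modules are polarizable, so Verdier duality $\DD$ fixes this
basis and sends $u$ to $u^{-1}$. If $Z$ has pure dimension $e$, we write
$\ic(Z)$ for $u^{-e}$ times the class of its intersection Hodge module. It
is self-dual and equals $(-u)^{-e}[\qq]$ on the smooth locus. The
\emph{weight polynomial} $P:\cK(Z)\to\qq[u^{\pm1}]$ is given by
$$P(\mathcal F)=\sum_{i,k}(-1)^iu^k\dim \mathrm{Gr}^W_kH^i_c(Z,\mathcal F),
\qquad P(Z)=P(\qq_Z).$$

All our stacks are quotients $[Z'/H]$ with $H$ a product of general linear
groups. For a map from such a stack to $Z$, the class of a direct image
with compact supports is the class computed on $Z'$ divided by $P(H)$. It
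lies in $\cK(Z)\otimes\qq(u)$. For the constant sheaf on a stack
$\mathfrak X$ we denote it by $[\mathfrak X\to Z]$.

The direct sum maps $M_\gamma\times M_{\gamma'}\to M_{\gamma+\gamma'}$ are
finite. Convolution along them, together with symmetric powers, makes the
series with coefficients in the $\cK(M_\gamma)\otimes\qq(u)$ into an
algebra of the kind considered in \S2. Both $\DD$ and $P$ respect the
commutative product and the Adams operations (see \cite{DM,Mei}). From now
on
$$A=1+\sum_{\gamma\in\Gamma}(-u)^{-(g-1)n^2}[\fM_\gamma\to M_\gamma],$$
and $\Omega_\gamma$ denotes the invariants of this series.

Fix a nonzero effective divisor $D$ on $\Sigma$.

\begin{definition}
$\fY_\gamma$ is the stack of triples $(E,\theta,\xi)$, where
$\theta:E\to E\otimes K(D)$ is odd, $(E,\theta)$ is semistable of class
$\gamma$, and $\xi$ is an odd endomorphism of $E|_D$. We equip it with the
function
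$$f=\mathrm{Res}_D\,\mathrm{Tr}(\theta\xi).$$
\end{definition}

The stack of semistable pairs $(E,\theta)$ with poles on $D$ is smooth,
since its obstruction spaces vanish by Serre duality and semistability.
The polar part of $\theta$ is a section of a vector bundle on it, with zero
locus $\fM_\gamma$. The stack $\fY_\gamma$ is the total space of the dual
bundle, and $f$ is the pairing with this section. Consequently the critical
points of $f$ are the pairs $(F,\xi)$ with $F\in\fM_\gamma$ and
$\xi\in\Ext^2(F,F)^*$. In other words, $\theta$ has no poles and $\xi$
extends to a global odd endomorphism commuting with $\theta$.

Let $Y_\gamma$ be the good moduli space of $\fY_\gamma$, and $N_\gamma$
that of the pairs with poles. Scaling $\xi$ makes
$\rho:Y_\gamma\to N_\gamma$ a cone, with vertex section $\iota$. A critical
point maps into the image of $\iota$ exactly when $\xi$ is nilpotent.
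Indeed, in that case $\xi$ vanishes on the graded object of the filtration
by the kernels of its powers, and otherwise some $\mathrm{Tr}\,\xi^k$ is
nonzero.

Triples of slope $\mu$ form an abelian category of homological dimension
one.\footnote{Their classes lie in a slightly larger semigroup, with
$\frac12\deg K(D)$ in place of $g-1$. The additional classes carry no
critical points and disappear when we take vanishing cycles.} Its Euler
form is $\chi(\gamma,\gamma')-2(pq'+qp')\deg D$, so the skew part is still
$\omega$. Let $\fY_\gamma^\zeta\subset\fY_\gamma$ be the locus which is
semistable in this category for the slope $\zeta/n$. Its moduli space
$Y^\zeta_\gamma$ is obtained by relative geometric invariant theory, and
the map $\nu:Y_\gamma^\zeta\to Y_\gamma$ is projective. On a single ray the
Euler form is symmetric, so the integrality theorem applies.

\begin{theorem}\label{integ}
\cite[Theorem 1.1]{Mei}, \cite[Theorem 1.2.7]{BDIKP}
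Let $I_\gamma$ be the class $\ic$ of the closure of the stable locus in
$Y^\zeta_\gamma$. For each ray $R$,
$$1+\sum_{\gamma\in R}(-u)^{-\dim\fY_\gamma}
[\fY_\gamma^\zeta\to Y^\zeta_\gamma]
=\Exp\Bigl(\kappa\sum_{\gamma\in R}I_\gamma\Bigr).$$
Up to shift and twist, the intersection complex in question is a summand of
the direct image of the constant sheaf of $\fY^\zeta_\gamma$.
\end{theorem}

Put $A^Y=1+\sum(-u)^{-\dim\fY_\gamma}[\fY_\gamma\to Y_\gamma]$. Each
Harder--Narasimhan stratum for $\zeta$ is an iterated vector bundle stack
over the product of its semistable factors. The ranks are given by the
Euler form, and with our normalization they produce exactly the twist in
the product $*$. Hence the invariants of $A^Y$ are the self-dual classes
$\nu_*I_\gamma$.

Let $\varphi$ be the vanishing cycle functor of $f$, with values in
monodromic mixed Hodge modules. We regard $\cK$ as a subgroup of their
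Grothendieck group by $u=-[\LL^{1/2}]$. We use three known properties.
\begin{itemize}
\item[(V1)] $\varphi$ commutes with duality, with proper direct images and
with the direct image to a good moduli space. By the Thom--Sebastiani
theorem it respects convolution and symmetric powers
\cite[\S\S3--4]{DM}, \cite{Kin}.
\item[(V2)] Suppose a function on a vector bundle of rank $r$ is the pairing
with a section $s$ of the dual bundle. Then the direct image with compact
supports of $\varphi\qq$ to the base is $\qq_{\{s=0\}}(-r)[-2r]$
\cite[Theorem A.1]{Dav}.
\item[(V3)] Let $ev$ and $gr$ be the maps from a stack of filtered objects
which forget the filtration and take the associated graded object. Then
$\varphi$ commutes with the hyperbolic localization $gr_!\,ev^*$
\cite{Ri,KPS}.
\end{itemize}

By (V2), applied along $\xi$, we have $A=\rho_!\varphi(A^Y)$. We also define
$$A^{\nil}=\iota^*\varphi(A^Y).$$
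By (V1) and base change, $A^\nil_\gamma$ is the normalized direct image to
$M_\gamma$ of the restriction of $\varphi\qq$ to the critical points with
$\xi$ nilpotent. Both $\rho_!\varphi$ and $\iota^*\varphi$ preserve the
factorization (\ref{fact}). So the invariants of $A$ and $A^\nil$ are
$$\Omega_\gamma=\rho_!\nu_*\varphi I_\gamma,\qquad
\Omega^{\nil}_\gamma=\iota^*\nu_*\varphi I_\gamma .$$
In particular $\Omega_\gamma$ has no denominators. The complex underlying
$\nu_*\varphi I_\gamma$ is locally constant along the orbits of the scaling
action, and on such complexes $\rho_!=\iota^!$. It follows that
$\Omega^\nil_\gamma=\DD\Omega_\gamma$.

By (V1) and the last assertion of Theorem \ref{integ}, $\varphi I_\gamma$ is
supported on the image of the critical points $(F,\xi)$ of
$\fY^\zeta_\gamma$. Such a point is the direct sum of a part where $\xi$ is
nilpotent and a part where $\xi$ is invertible. If the second part is
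nonzero, its class is neutral, because $\xi$ is odd. Its class is also
proportional to $\gamma$, because it is a summand of a $\zeta$-semistable
object. So if $\gamma$ is not neutral, $\nu_*\varphi I_\gamma$ is supported
on the vertex section and $\Omega_\gamma=\Omega_\gamma^\nil$.

For any $\gamma$, the coefficients of $\Omega_\gamma-\DD\Omega_\gamma$ in
the standard basis change sign under $u\mapsto u^{-1}$. They are therefore
divisible by $\kappa^{-1}=u^{-1}-u$, with symmetric quotient. Since neutral
classes lie in the kernel of $\omega$, we arrive at the following
statement.

\begin{proposition}\label{dual}
The invariants $\Omega_\gamma$ of $A$ lie in $\cK(M_\gamma)$, and the
invariants of $A^\nil$ are their duals. There are self-dual classes
$B_\gamma\in\cK(M_\gamma)$, zero unless $\gamma$ is neutral, such that
$$\Omega_\gamma-\DD\Omega_\gamma=(u^{-1}-u)B_\gamma,\qquad
A=A^\nil\cdot\Exp\Bigl(\sum_\gamma B_\gamma\Bigr).$$
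In particular $A^\nil$ and $B_\gamma$ depend neither on $D$ nor on $\zeta$.
\end{proposition}

\section{Local description}

In this section we describe a neighborhood of a polystable point
$F=(E,\theta)$. We use this first to identify the generic points of
$M_\gamma$, and then to bound the weights of $A$ and $A^\nil$.

Let $\lih=\lih_0\oplus\lih_1$ be the algebra of all endomorphisms of $E$
commuting with $\theta$, graded by parity. Then $G_F=\mathrm{Aut}(F)$ has
Lie algebra $\lih_0$, and $\Ext^2(F,F)=\lih_1^*$. If $F$ is stable, $\lih$
is a graded division algebra, so there are two possibilities. In
\emph{type I}, $\lih=\cc$ and $F$ stays stable when the grading is
forgotten. In \emph{type II}, $\lih=\cc\oplus\cc$ and the ungraded Higgs
bundle is $\mathcal E\oplus\mathcal E^-$. Here $\mathcal E$ is stable,
$\mathcal E^-$ is obtained from it by changing the sign of the Higgs field,
and $\mathcal E\not\cong\mathcal E^-$. The stable points of type I form a
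smooth open subset $M_\gamma^\circ\subset M_\gamma$ of dimension $d$.

For a polystable $F$, the ungraded Higgs bundle is accordingly
\begin{equation}\label{dec}
\bigoplus_{i\in \mathrm I}\mathcal E_i\otimes U_i\ \oplus\
\bigoplus_{i\in \mathrm{II}}(\mathcal E_i\oplus\mathcal E_i^-)\otimes U_i ,
\end{equation}
with pairwise nonisomorphic stable summands. For $i\in\mathrm I$ the space
$U_i$ is graded. The algebra $\lih$ is the product of factors $\lih^i$,
equal to $\mathfrak{gl}(U_i)$ in type I and to $\mathfrak{gl}(U_i)^2$ in
type II. In the latter case the odd elements are the pairs $(t,-t)$. Put
$$m_i=\dim U_i,\qquad \ell_i=(g-1)(\rk\mathcal E_i)^2+1\ge2.$$
The points of $M_\gamma$ with the same discrete data as $F$ form a
constructible set of dimension at most
$$\delta=\sum_{\mathrm I}\ell_i+2\sum_{\mathrm{II}}\ell_i.$$

Let $\Lambda=\Lambda_0\oplus\Lambda_1$ be the cokernel of
$[\theta,\cdot]:H^0(\End E)\to H^0(\End E\otimes K)$, graded by the parity
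of the target. It is a Lagrangian subspace of the symplectic space of
infinitesimal deformations of the ungraded Higgs bundle. The units of
$\lih$, together with the antisymplectic involution defined by the grading,
generate a reductive group preserving $\Lambda$. So $\Lambda$ has an
invariant Lagrangian complement. Taking fixed vectors of the involution, we
find
$$V_F:=\Ext^1(F,F)=\Lambda_1\oplus\Lambda_0^*.$$
The quadratic obstruction map $Q:V_F\to\lih_1^*$ is the restriction of the
moment map. Up to a constant it is therefore given by
\begin{equation}\label{bilinear}
\langle \xi,Q(x,y)\rangle=\langle y,[\xi,x]\rangle,
\qquad x\in\Lambda_1,\ y\in\Lambda_0^*,\ \xi\in\lih_1 .
\end{equation}

The deformation algebra of a polystable Higgs bundle is formal
\cite{GM}, \cite[\S10]{Si}. The proof is compatible with the involution and
with $G_F$, because $E_0$ and $E_1$ are orthogonal for the harmonic metric.
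Hence $\fM_\gamma$ at $F$ and $[Q^{-1}(0)/G_F]$ at $0$ have isomorphic formal
neighborhoods. By \cite{AHR} they have a common \'etale neighborhood, pulled
back from the moduli spaces.

We now have two equivariant presentations of this germ as a zero scheme,
one by $Q$ and one by the polar part of $\theta$. In both, the cokernel of
the differential is $\lih_1^*$. Use the implicit function theorem to split
off from the second a summand of the form $z\mapsto z$. After an \'etale
change of coordinates, we are left with two equivariant surjections from
the same free module onto the same ideal. Since $G_F$ is reductive, they
differ near the origin by an automorphism of the module. Thus, \'etale
locally over $N_\gamma$, the pair $(\fY_\gamma,f)$ is
$[(V_F\times\lih_1)/G_F]$ with the function (\ref{bilinear}), up to adding a
nondegenerate pairing $\langle z^*,z\rangle$. By (V2) this pairing has no
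effect on normalized vanishing cycles.

We first show that $M_\gamma^\circ$ is dense when $\gamma$ is not rigid. Near
a stable point of type II, $M_\gamma$ is defined by one equation in a space
of dimension $d+1$. Such points form a set of dimension at most
$2(g-1)p^2+2$, which is less than $d=4(g-1)p^2+1$. So they are limits of
points of type I, and it suffices to consider sums of stable objects of
type I.

Suppose two summands $F_1,F_2$ satisfy
$|\omega(\gamma_1,\gamma_2)|<(g-1)n_1n_2$. After tensoring one of them with
a general line bundle of degree zero, we have $\lih_1=0$ for
$F_1\oplus F_2$. By (\ref{euler}), $\Ext^1(F_1,F_2)$ and $\Ext^1(F_2,F_1)$
are both nonzero. The local model then shows that $F_1\oplus F_2$ is a limit
of stable objects of type I, and we can reduce the number of summands.

To see when this fails, put $k_i=\min(p_i,q_i)$ and $r_i=|p_i-q_i|$. We have
$\omega(\gamma_1,\gamma_2)=2(p_1-q_1)\tau_2-2(p_2-q_2)\tau_1$, so
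Theorem \ref{bgg} (1) gives
$$\frac{|\omega(\gamma_1,\gamma_2)|}{g-1}\le 2(r_1k_2+r_2k_1)
=n_1n_2-4k_1k_2-r_1r_2 .$$
The reduction can fail only if, after renumbering, $r_1=0$, $k_2=0$ and
$|\tau_1|=(g-1)k_1$. This cannot hold for every pair among three summands.
If there are only two summands, it says that $\gamma$ is rigid. We have
shown the following.

\begin{proposition}\label{dense}
If $\gamma$ is not rigid, $M^\circ_\gamma$ is dense in $M_\gamma$.
\end{proposition}

We turn to the weights, which we measure as follows.

\begin{definition}
Let $x\in\cK(Z)\otimes\qq(u)$, and let $i_T:T\to Z$ be a smooth irreducible
locally closed subvariety. We say that $x$ has \emph{order $\ge m$ along
$T$} if, after shrinking $T$, the coefficients of $i_T^!x$ in the standard
basis lie in $u^m\cO$. It has \emph{order $\ge m$} if this holds for every
$T$.
\end{definition}

Framing $E$ at a point of $\Sigma$ presents $\fM_\gamma$ as a quotient by
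$H=GL_p\times GL_q$. So $P(H)A_\gamma$ and $P(H)A_\gamma^\nil$ are classes of
actual complexes on $M_\gamma$. We estimate the weights of their costalks at
$F$. Let $\Xi$ be $\lih_1$ in the first case and the set of nilpotent
elements of $\lih_1$ in the second. In the local model these complexes are
conic for the scaling of $V_F$. The costalk at the vertex is therefore the
compactly supported cohomology of the whole cone. We compute it by applying
(V2) to (\ref{bilinear}), this time along $y$. The result is
\begin{equation}\label{costalk}
H^*_c\bigl(H\times_{G_F}\{(x,\xi)\in\Lambda_1\times\Xi\,:\,[\xi,x]=0\}\bigr),
\end{equation}
with the weights shifted by
$\dim\lih_0-\dim\lih_1+\dim\Lambda_0-\dim\Lambda_1$.

Fix $\xi\in\Xi$. Let $G_\xi\subset G_F$ be its stabilizer and
$\liz=\liz_0\oplus\liz_1=\prod\liz^i$ its centralizer in $\lih$. The part of
the variety in (\ref{costalk}) lying over the orbit of $\xi$ is a vector
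bundle over $H/G_\xi$, with fiber $\ker(\xi:\Lambda_1\to\Lambda_0)$. The
group $G_\xi$ is connected, being the group of units of an algebra. So
$H/G_\xi$ has the homotopy type of a closed oriented manifold. By
Poincar\'e duality on that manifold, the top cohomology class has strictly
larger weight than any other. Hence the lowest weight of $H_c^*(H/G_\xi)$ is
the order of vanishing of $P(H)/P(G_\xi)$ at $u=0$. If $R_\xi$ is a Levi
factor of $G_\xi$, then $P(G_\xi)$ vanishes to order
$$2\dim\liz_0-\dim R_\xi-\rk R_\xi\le 2\dim\liz_0-2s.$$
Here $s$ is the number of indices in (\ref{dec}), each of which contributes
a central $\cc^*$.

The trace form on $\lih$ identifies the cokernels of
$\xi:\lih_1\to\lih_0$ and $\xi:\lih_0\to\lih_1$ with the duals of $\liz_0$
and $\liz_1$. In particular
$\dim\lih_0-\dim\lih_1=\dim\liz_0-\dim\liz_1$. Let $r(\xi)$ be the sum of the
dimensions of the kernel and the cokernel of $\xi:\Lambda_1\to\Lambda_0$.
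Adding up, the shifted weights contributed by the orbit of $\xi$ exceed the
order of $P(H)$ by at least
$$w(\xi)=r(\xi)-\dim\liz+2s.$$

We bound $r(\xi)$ using the decomposition of $\Lambda$ into blocks given by
(\ref{dec}). For ungraded Higgs bundles, Serre duality gives an exact
sequence
$$0\to\Lambda(\mathcal E,\mathcal E')\to\Ext^1(\mathcal E,\mathcal E')
\to\Lambda(\mathcal E',\mathcal E)^*\to0 .$$
It shows that $\dim\Lambda(\mathcal E_i,\mathcal E_i)=\ell_i$. So for each
$i$, of either type, the diagonal blocks of $\Lambda$ form $\ell_i$ copies of
the adjoint module $\lih^i$, some possibly with reversed parity. By the
remark on the trace form, each copy contributes $\dim\liz^i$ to $r(\xi)$.

For $i\in\mathrm{II}$ there are also the two blocks attached to
$(\mathcal E_i,\mathcal E_i^-)$ and $(\mathcal E_i^-,\mathcal E_i)$. The
grading involution exchanges them, and the exact sequence shows that they
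are nonzero. Both the even and the odd part of their sum project
isomorphically onto
$\Lambda(\mathcal E_i,\mathcal E_i^-)\otimes\End U_i$. There the element
$(t,-t)$ acts by $x\mapsto-(tx+xt)$. If $\xi$ is nilpotent, so is this
operator, and it contributes at least $2$ more to $r(\xi)$.

Finally, $\dim\liz^i\ge m_i$ in type I and $\dim\liz^i\ge2m_i$ in type II.
Putting $\epsilon=1$ for nilpotent $\xi$ and $\epsilon=0$ otherwise, we obtain
\begin{equation}\label{key}
w(\xi)-\delta\ \ge\ \sum_{\mathrm I}\bigl((\ell_i-1)(m_i-1)+1\bigr)
+2\sum_{\mathrm{II}}\bigl((\ell_i-1)(m_i-1)+\epsilon\bigr).
\end{equation}
The right side is always nonnegative. Since $\ell_i\ge2$, it is at least $2$
for nilpotent $\xi$ unless $F\in M_\gamma^\circ$.

These bounds for single orbits pass to the whole of (\ref{costalk}). This is
clear in the nilpotent case, where there are finitely many orbits. For
$\Xi=\lih_1$, push forward to the space of characteristic polynomials of the
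components of $\xi$. Each fiber is a finite union of the pieces above, whose
cohomology is of Hodge--Tate type. So, on the strata of a stratification,
the weight graded pieces of the direct images are Tate twists of local
systems with finite monodromy. Taking compactly supported cohomology cannot
lower the weights of such local systems.

Now let $F$ be a general point of a subvariety $T\subset M_\gamma$, so that
$\dim T\le\delta$. A smooth Hodge module of weight $w$ on $T$ has costalks of
weight $w+\dim T$. Therefore (\ref{key}) bounds the weights along $T$, and
after dividing by $P(H)$ we get the estimate we were after.

\begin{proposition}\label{est}
$A_\gamma$ and $A^\nil_\gamma$ have order $\ge0$. Moreover $A^\nil_\gamma$ has
order $\ge2$ along every subvariety of $M_\gamma\setminus M^\circ_\gamma$.
\end{proposition}

\section{The truncation theorem}

In this section we identify the intersection complex of $M_\gamma$ and then
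pass to cohomology. We begin with three properties of the order.

(a) \emph{Classes of order $\ge0$ are closed under products and Adams
operations.} Stratifying, we write such a class as an $\cO$-linear
combination of classes $j_*\mathcal V$. Here $j$ is the inclusion of a smooth
stratum and $\mathcal V$ is a smooth Hodge module, normalized to weight zero
by a power of $u$. Products and Adams operations give $\cO$-linear
combinations of direct summands of convolutions of the $j_*\mathcal V$. The
direct sum maps are finite, and the $!$-restriction of a smooth Hodge module
to a smooth subvariety raises its weight by the codimension. So by base
change the generic $!$-restrictions of these convolutions, and hence of their
summands, have only composition factors of weight $\ge0$.

(b) \emph{The class $\ic(Z)$ has order $\ge0$, and order $\ge1$ along every
$T$ with $\dim T<\dim Z$.} Indeed, the generic $!$-restriction to such a $T$
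lies in perverse degrees $k\ge1$, and by purity it has weights $\ge k$ in
degree $k$.

(c) \emph{A self-dual element of $\cK(Z)$ of order $\ge1$ is zero.}
Otherwise, take $T$ open in a maximal support of the basis elements that
occur. The coefficients along $T$ lie in $u\qq[u]$ and are invariant under
$u\mapsto u^{-1}$, so they vanish. This is a contradiction.

By Proposition \ref{dual}, the classes
$$\Omega^\flat_\gamma=\Omega_\gamma-u^{-1}B_\gamma
=\DD\Omega_\gamma-uB_\gamma\ \in\cK(M_\gamma)$$
are self-dual. They are the invariants of the series
$$A^\flat=A^\nil\cdot\Exp\Bigl(-\kappa u\sum_\gamma B_\gamma\Bigr).$$
Since $\Exp(\sum B_\gamma)=A/A^\nil$, Proposition \ref{est} and (a) show that
each $B_\gamma$ has order $\ge0$. As $\kappa u\in u^2\cO$, it follows that
$A^\flat_\gamma-A^\nil_\gamma$ has order $\ge2$.

Let $J_\gamma$ be the class $\ic$ of the closure of $M_\gamma^\circ$. Over
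$M^\circ_\gamma$ we have $\lih_1=0$ and the stack is a $\cc^*$-gerbe. So on this
open set
$$A^\nil_\gamma=\frac{(-u)^{1-d}}{u^2-1}[\qq]=\kappa J_\gamma.$$
Along subvarieties of the complement, both $A^\nil_\gamma$ and
$\kappa J_\gamma$ have order $\ge2$, by Proposition \ref{est} and (b). Thus
$A^\flat_\gamma-\kappa J_\gamma$ has order $\ge2$.

Assume by induction that $\Phi_{\gamma'}(\Omega^\flat)=J_{\gamma'}$ for all
$\gamma'$ of smaller rank than $\gamma$. By Proposition \ref{univ} (2), (a) and
(b), the class $A^\flat_\gamma-\kappa\Phi_\gamma(\Omega^\flat)$ also has order
$\ge2$. Hence $\Phi_\gamma(\Omega^\flat)-J_\gamma$ has order $\ge1$. By
Proposition \ref{univ} (1) it is a self-dual element of $\cK(M_\gamma)$, so it
vanishes by (c). Together with Proposition \ref{dense}, this proves the
following theorem.

\begin{theorem}\label{sheaf}
For every $\gamma\in\Gamma$ we have $\Phi_\gamma(\Omega^\flat)=J_\gamma$. If
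$\gamma$ is not rigid, this class is $\ic(M_\gamma)$.
\end{theorem}

To obtain numbers we still have to find $P(B_\gamma)$. Following
\cite{Sch,MS}, call a vector bundle \emph{positive} if all its
Harder--Narasimhan slopes are $\ge0$. Positivity passes to quotients and
extensions, and the positive graded bundles of class $\gamma$ form a smooth
stack $\fB_\gamma$ of finite type. For the moment we allow all slopes, and we
work modulo classes whose rank or degree exceeds a fixed large bound. There
is a number $\mu_0$, depending only on $g$ and the bound for the rank, such
that the underlying bundle of a semistable Higgs bundle of slope $\ge\mu_0$
is positive \cite[\S2]{MS}. Choose $D$ so large that
$H^1(\mathcal{H}om(E,E')\otimes K(D))=0$ for all the positive bundles under
consideration. Then the stack $\fY^+_\gamma$ of all triples $(E,\theta,\xi)$
with $E\in\fB_\gamma$ is a vector bundle over $\fB_\gamma$. With formal
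variables $z^\gamma$, put
$$C=1+\sum_\gamma(-u)^{-\dim\fY^+_\gamma}
P(\varphi\qq_{\fY^+_\gamma})\,z^\gamma .$$
Define $C^\nil$ in the same way, restricting $\varphi\qq$ to nilpotent $\xi$.
We compare $C$ with $C^\nil$ in two ways.

First apply (V2) along $\theta$. By Serre duality and Riemann--Roch, the
coefficient of $z^\gamma$ in $C$ is $(-u)^{-(g-1)(p-q)^2}$ times $P$ of the
stack of pairs $(E,\xi)$, where $E\in\fB_\gamma$ and $\xi$ is a global odd
endomorphism. The same holds for $C^\nil$ with $\xi$ nilpotent. A pair splits
canonically into its nilpotent and invertible parts, and the invertible part
amounts to a positive bundle $E_0$ with an automorphism $\xi^2$. Over a finite
field, the volume of the stack of bundles with an automorphism is the number
of isomorphism classes of bundles. By the Krull--Schmidt theorem, as in
\cite{Sch}, we get
\begin{equation}\label{one}
C=C^\nil\cdot\Exp\Bigl(\sum_{p,a}h^+_{p,a}\,z^{(p,p,a,a)}\Bigr).
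\end{equation}
Here $h^+_{p,a}$ is the number of absolutely indecomposable positive bundles
of rank $p$ and degree $a$, with every Frobenius eigenvalue on $H^1$ of the
curve replaced by $u$. For large $a$ every indecomposable bundle is positive.
The number is then independent of $a$ by \cite{Mel}, and by \cite{Sch} it gives
\begin{equation}\label{hp}
h_p(u)=u^{-2(g-1)p^2-2}\,P(\mathrm{Higgs}_{p,1}),
\end{equation}
where $\mathrm{Higgs}_{p,1}$ is the smooth moduli space of ordinary Higgs
bundles of rank $p$ and degree $1$. This polynomial is given by the formula of
Hausel and Rodriguez-Villegas, proved in \cite{Mel}. For instance
$h_1=(1-u)^{2g}$.

Second, filter a critical point $(F,\xi)$ of $\fY^+_\gamma$ by the steps of slope
$\ge\mu_0$ in the Harder--Narasimhan filtration of $F$. The endomorphism $\xi$
preserves this filtration, since reversing the parity does not affect
stability. It is nilpotent if and only if it is so on each graded piece. The
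bundle $E$ is positive if and only if the last quotient, whose slopes are
$<\mu_0$, has positive underlying bundle. By our choice of $D$, the map $gr$ on
filtered triples with positive graded pieces is an iterated vector bundle
stack. So (V3) and the Thom--Sebastiani theorem give
\begin{equation}\label{two}
C=\Bigl(\mathop{{\prod}^*}_{\mu\ge\mu_0}P(A^{(\mu)})\Bigr)*C_<,\qquad
C^\nil=\Bigl(\mathop{{\prod}^*}_{\mu\ge\mu_0}P(A^{\nil,(\mu)})\Bigr)*C^\nil_< .
\end{equation}
The superscript $(\mu)$ records the slope and the products are in decreasing
order. Apart from their constant terms, $C_<$ and $C_<^\nil$ involve only
classes of slope $<\mu_0$.

Combining (\ref{one}), (\ref{two}) and Proposition \ref{dual}, we find
$$\Exp\Bigl(\sum_{\mu(\gamma)\ge\mu_0}P(B_\gamma)z^\gamma
-\sum_{p,a}h^+_{p,a}z^{(p,p,a,a)}\Bigr)=C_<^\nil/C_< .$$
The plethystic logarithm of the right side has no terms of slope $\ge\mu_0$.
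So $P(B_\gamma)=h_p$ for neutral classes of large slope. Tensoring with a line
bundle does not change $P(B_\gamma)$, and we conclude the following.

\begin{proposition}\label{B}
If $\gamma=(p,p,a,a)$, then $P(B_\gamma)=h_p(u)$.
\end{proposition}

It remains to apply $P$ to Theorem \ref{sheaf}. The Hitchin map from $M_\gamma$
to an affine space is proper, and it is equivariant for the scaling of
$\theta$, which contracts the base. Hence $IH^k(M_\gamma)$ is both a global
cohomology group and a stalk of a pure complex, and so it is pure of weight
$k$. By Poincar\'e duality, $IP_t(M_\gamma)$ is $t^dP(\ic(M_\gamma))$ evaluated at
$u=-1/t$.

To pass to $PU(p,q)$, let $M'\subset M_\gamma$ be a fiber of the determinant map.
Then $M_\gamma$ is the quotient of $M'\times\mathrm{Pic}^0$ by the finite group
$\mathrm{Pic}^0[n]$. This group acts trivially on $H^*(\mathrm{Pic}^0)$, and
$M'/\mathrm{Pic}^0[n]=M_\gamma/\mathrm{Pic}^0$. This completes the proof of our
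main result.

\begin{theorem}\label{main}
Let $g\ge2$ and $\mu\in\qq$. Let $\Omega_\gamma(u)z^\gamma$ be the invariants
(\ref{fact}) of the series
$$1+\sum_{\gamma\in\Gamma}(-u)^{-(g-1)n^2}P(\fM_\gamma)\,z^\gamma .$$
Put $\Omega^\flat_\gamma(u)=\Omega_\gamma(u)-u^{-1}h_p(u)$ if $\gamma=(p,p,a,a)$,
with $h_p$ as in (\ref{hp}), and $\Omega^\flat_\gamma(u)=\Omega_\gamma(u)$
otherwise. Then for every $\gamma\in\Gamma$ which is not rigid,
$$IP_t(M_\gamma)=t^{(g-1)n^2+1}\,\Phi_\gamma(\Omega^\flat)\big|_{u=-1/t}.$$
Here $\Phi_\gamma$ is the polynomial (\ref{phi}), with
$\Omega^\flat_{\gamma'}(u^k)$ substituted for $\Psi^k\Omega_{\gamma'}$. For a
rigid class, $IP_t(M_\gamma)$ is the product of the polynomials of the two
non-rigid factors in Theorem \ref{bgg} (3). The corresponding component of
$X(PU(p,q))$ has intersection Poincar\'e polynomial
$IP_t(M_\gamma)/(1+t)^{2g}$.
\end{theorem}

All the input in this formula is known. Mozgovoy and Schiffmann \cite{MS}
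express the volume of $\fM_\gamma$ over a finite field in terms of the zeta
function of the curve, by a residue formula followed by a Harder--Narasimhan
recursion. One gets $P(\fM_\gamma)$ by replacing each Frobenius eigenvalue on
$H^1$ by $u$ and the size of the field by $u^2$.

Finally we let the curve vary in a family of pointed curves over a smooth
connected variety $S$. Our constructions can be made over the generic point
of $S$. We replace each group $\cK$ by its direct limit over dense open subsets
of $S$, use fiber products and relative duality, and shift degrees and weights
by $\dim S$. Theorem \ref{integ} and (V1)--(V3) are applied to the total spaces.
Proposition \ref{est} was proved by bounding the weights of actual complexes,
and by generic base change such a bound can be checked on a general fiber. So
Theorem \ref{sheaf} and the two comparisons of $C$ with $C^\nil$ hold over a
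dense open subset of $S$. They express the class of $IH_c^*(M_\gamma)$, as a
weight graded local system, by products and Adams operations in the classes of
the stacks $\fM_{\gamma'}$ and of the stacks of positive bundles with an
automorphism.

Spread out these stacks over a finitely generated ring. By \cite{MS,Sch}, the
traces of Frobenius on their $\ell$-adic classes are fixed rational functions of
the Frobenius eigenvalues on $H^1$. By the Chebotarev theorem, their virtual
characters on the algebraic monodromy group are then invariant under
translation by the subgroup acting trivially on $H^1$. So every irreducible
constituent of nonzero multiplicity is trivial on this subgroup. This property
is preserved by products and Adams operations. The groups $IH_c^k(M_\gamma)$ have
distinct weights, so there is no cancellation among them. They are also
semisimple local systems, since they underlie polarizable variations of Hodge
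structure. Dualizing, we obtain an analogue of Kiem's result \cite{Kiem} on the
mapping class group action for $SU(2)$.

\begin{theorem}
Over a dense open subset of $S$ the groups $IH^k(M_\gamma)$ form local systems
whose monodromy factors through the action on $H^1(\Sigma)$.
\end{theorem}

\section{$U(1,1)$ and $U(2,1)$ cases}

In this section $\mu=0$. We use the abbreviations
$$\varepsilon=(-u)^{1-g},\qquad j=\frac{(1-u)^{2g}}{\LL-1},\qquad
\beta=\frac{j\,(1-u^3)^{2g}}{(\LL-1)(\LL^2-1)}.$$
Thus $j$ and $\beta$ are the values of $P$ on the stacks of all bundles of degree
zero and ranks one and two. Let $s_k=P(\mathrm{Sym}^k\Sigma)$, which is zero for
$k<0$, and write $A_{pq}$ for $P(A_{(p,q,0,0)})$. Then
$$A_{10}=A_{01}=\varepsilon j,\qquad
A_{20}=\varepsilon^4\Bigl(\beta-\frac{j^2\LL^{g-1}}{\LL^2-1}\Bigr).$$

Consider first the neutral class $\gamma=(1,1,0,0)$. Every Higgs bundle of this
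class is semistable. The Higgs fields form a space of dimension $2g$ if
$E_0\cong E_1$, and of dimension $2g-2$ otherwise. This gives
$A_{11}=j(j+\LL+1)$. Here $\Phi_\gamma=\Omega_\gamma$ and
$\kappa\Omega_\gamma(u)=A_{11}-A_{10}A_{01}$. Subtracting $u^{-1}h_1$, we find for
the component of $X(PU(1,1))$ with Euler class zero
$$IP_t=(1+t)^{2g}\,\frac{1-t^{2g-2}}{1-t^2}+t^{2g-4}+2t^{2g-2}.$$
For $g=2$ this is $(1+t)^4+1+2t^2$, which can be checked directly. The Higgs
moduli space then has two irreducible components. One is the cone over
$\mathbb P^1\times\mathbb P^1$ where $E_0\cong E_1$, and it contributes $1+t^2$.
The other has a small resolution by a line bundle over the Jacobian blown up at
the origin, and it contributes $(1+t)^4+t^2$.

Next let $\gamma=(2,1,a,-a)$ with $0<|a|\le g-1$. Its only decomposition is into
$\gamma_1=(1,1,a,-a)$ and $\gamma_2=(1,0,0,0)$, and
$\omega(\gamma_1,\gamma_2)=-2a$. For either ordering of the two rays, the
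recursion (\ref{phi}) gives
$$\kappa\,\Phi_\gamma=A_\gamma-\LL^{2|a|}A_{\gamma_1}A_{\gamma_2}.$$
When $|a|=g-1$ the right side vanishes, in agreement with the absence of stable
objects in a rigid class.

Finally let $\gamma=(2,1,0,0)$. To find $A_{21}$, we bound the degrees of the line
subbundles of $E_0$ and count all Higgs fields. By Serre duality this amounts to
counting odd endomorphisms $\xi$. We then remove the unstable strata and let the
bound tend to infinity. In units of $\varepsilon j\LL^{1-g}$ the contributions are
as follows. The case $\xi=0$ gives $\beta\LL^{g-1}$, and the cases where exactly
one of the two components of $\xi$ is nonzero give $2\beta\LL^{1-g}$. The case
$\xi^2|_{E_1}\ne0$ gives $j(\LL-1)\LL^{g-1}$. In the remaining case both components
have the same number $k\ge0$ of zeros, and we get $\LL^{2g-2-2k}s_k^2$. The
unstable strata account for $j^2+2js_{2g-2-k}$ for each $k\ge1$. Therefore
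\begin{multline*}
A_{21}=\varepsilon j\LL^{1-g}\Bigl\{\beta(\LL^{g-1}+2\LL^{1-g})
+j(\LL-1)\LL^{g-1}+\LL^{2g-2}\\
+\sum_{k\ge1}\bigl(\LL^{2g-2-2k}s_k^2-j^2-2js_{2g-2-k}\bigr)\Bigr\}.
\end{multline*}
For $k>2g-2$ we have $s_k=j(\LL^{k-g+1}-1)$, so the tail of the sum consists of two
geometric series in $\LL^{-1}$. The form $\omega$ vanishes on all the classes
involved, and $\gamma$ is not neutral. Theorem \ref{main} now gives the following.

\begin{proposition}
The component of $X(PU(2,1))$ containing the trivial representation has
$$IP_t=\frac{t^{9g-8}}{(1+t)^{2g}}\cdot
\frac{A_{21}-A_{10}A_{11}-A_{10}A_{20}+A_{10}^3}{\kappa}\bigg|_{u=-1/t}.$$
For $g=2$ this equals
$$(1+t)^4(1+2t^2+4t^3+4t^4+4t^5+2t^6+t^8)
+t^6\bigl(1+t^4+(1+4t+t^2)^2\bigr).$$
\end{proposition}

\end{document}
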